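\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newcommand\BC{{\mathbb C}}
\newcommand\BF{{\mathbb F}}
\newcommand\BK{{\mathbb K}}
\newcommand\BQ{{\mathbb Q}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\bB{{\mathbf B}}
\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bK{{\mathbf K}}
\newcommand\bL{{\mathbf L}}
\newcommand\bM{{\mathbf M}}
\newcommand\bP{{\mathbf P}}
\newcommand\bQ{{\mathbf Q}}
\newcommand\bS{{\mathbf S}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\bV{{\mathbf V}}
\newcommand\bX{{\mathbf X}}
\newcommand\bY{{\mathbf Y}}
\newcommand\bZ{{\mathbf Z}}
\newcommand\Go{{\bG^0}}
\newcommand\Lo{{\bL^0}}
\newcommand\Mo{{\bM^0}}
\newcommand\Po{{\bP^0}}
\newcommand\Qo{{\bQ^0}}
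\newcommand\Gun{{\bG^1}}
\newcommand\Lun{{\bL^1}}
\newcommand\Mun{{\bM^1}}
\newcommand\GoF{{(\Go)^F}}
\newcommand\LoF{{(\Lo)^F}}
\newcommand\MoF{{(\Mo)^F}}
\newcommand\GunF{{(\Gun)^F}}
\newcommand\LunF{{(\Lun)^F}}
\newcommand\Qlbar{{\overline\BQ_\ell}}
\newcommand\inv{^{-1}}
\newcommand\lexp[2]{{}^{#1}{#2}}
\newcommand\sR{{}^*\!R}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Sh{sh}
\DeclareMathOperator\Trace{Trace}
\newcommand\ShFsF{\Sh_{F/\sigma F}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\title[The Mackey formula and Shintani descent]
{The Mackey formula and Shintani descent for disconnected reductive groups}
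\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Mackey formula for Lusztig induction in an arbitrary, possibly
disconnected, reductive group over a finite field. We also show, in every
characteristic, that Shintani descent commutes with Lusztig induction and
preserves geometric Lusztig series.
\end{abstract}
\maketitle

\section{Introduction}
Let $\bG$ be a linear algebraic group over $\overline\BF_p$ with reductive
identity component $\Go$; such a group will be called reductive, whether or
not it is connected. Let $F$ be a Steinberg endomorphism of $\bG$, that is,
an endomorphism some power of which is a Frobenius endomorphism. Digne and
Michel extended Lusztig induction to $\bG^F$ in \cite{DM94}. They developed
it further in \cite{DM15}, mainly on the rational points of one $F$-stable
connected component $\Gun$.

Two results of \cite{DM15} come with restrictions. The Mackey formula
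\cite[Theorem 2.6]{DM15} is obtained when the parabolic subgroups are
$F$-stable or when one of the two ``Levis'' is a ``torus''. The commutation
of Lusztig induction with Shintani descent \cite[Proposition 8.1]{DM15} is
obtained in good characteristic, when $\Gun$ has order prime to $p$ in
$\bG/\Go$. Since then C\'\i a \cite{Ci} has proved the Mackey formula for a
class of groups with $|\bG/\Go|$ prime to $p$, and Cotner \cite{Co} has
completed its proof for connected groups.

Here we remove all the restrictions from both results. For the Mackey formula
the main new case is that of components of order divisible by $p$, such as
those given by graph automorphisms of order $p=2$ or $3$; the character
formula does not reduce these to connected groups. Earlier work, and the ideas
we take from it, are described at the beginning of sections \ref{global},
\ref{shintani} and \ref{series}.

In section \ref{prel} we fix the notation and recall what we need on
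Lefschetz numbers and Lusztig series.

In section \ref{global} we prove the Mackey formula on the whole of $\bG^F$
(Theorem \ref{mackey}), with no assumption on the group, the field or the
parabolic subgroups. It follows that Lusztig induction does not depend on the
parabolic subgroup. The proof is case-free and does not assume the connected
case.

In section \ref{component} we deduce the formula on a component. In
particular the conclusion of \cite[Theorem 2.6]{DM15} always holds.

In section \ref{shintani} we show that Shintani descent commutes with Lusztig
induction for every component and in every characteristic
(Theorem \ref{sh R}).

Finally, in section \ref{series} we show that Shintani descent preserves
geometric Lusztig series (Theorem \ref{sh series}). For connected groups this
proves a conjecture made by Digne and Michel in \cite{DM20}.

\section{Preliminaries}\label{prel}
We write $\lexp xy=xyx\inv$ and $y^x=x\inv yx$, and we denote by
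$\cL:x\mapsto x\inv F(x)$ the Lang map. Let $q>1$ be a real number such that
some $F^n$ is the Frobenius endomorphism of an $\BF_{q^n}$-structure. The
eigenvalues of $F$ on the character lattice of an $F$-stable torus $\bS$ have
absolute value $q$, and $|\bS^F|=|\det(F-1)|$. We fix a prime $\ell\ne p$ and
identify $\Qlbar$ with $\BC$.

An automorphism $\alpha$ of finite order of a quasi-projective variety $\bX$
acts on the groups $H^i_c(\bX)=H^i_c(\bX,\Qlbar)$ by $(\alpha\inv)^*$. We put
$\Lambda(\alpha,\bX)=\sum_i(-1)^i\Trace(\alpha\mid H^i_c(\bX))$ and use the
following standard facts (see \cite[\S3]{DL} and \cite[Chapter 10]{DM91}).
This number is an integer. If $\Phi$ is a Frobenius endomorphism of $\bX$
commuting with $\alpha$, then
\begin{equation}\label{count}
\Lambda(\alpha,\bX)=-\lim_{t\to\infty}\sum_{j\ge1}|\bX^{\alpha\Phi^j}|\,t^j,
\end{equation}
the series being a rational function of $t$. Lefschetz numbers are additive
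on finite partitions into stable locally closed subvarieties, multiplicative
on products, invariant under equivariant bijective morphisms, and equal to $1$
on an affine space. If a finite group $A$ acts on $\bX$ and commutes with
$\alpha$, then $\Lambda(\alpha,\bX/A)=|A|\inv\sum_{a\in A}\Lambda(\alpha
a,\bX)$. Writing $\alpha_p$ and $\alpha_{p'}$ for the $p$-part and the
$p'$-part of $\alpha$, we have by \cite[3.2]{DL}
\begin{equation}\label{fixed}
\Lambda(\alpha,\bX)=\Lambda(\alpha,\bX^{\alpha_{p'}}).
\end{equation}

We say that a closed subgroup $\bL$ of $\bG$ is \emph{of Levi type} if $\Lo$
is a Levi subgroup of a parabolic subgroup $\Po=\Lo\ltimes\bU$ of $\Go$
normalized by $\bL$. We regard $\Po$ as part of the data. The ``Levis''
$N_\bG(\Lo\subset\Po)$ of \cite{DM94,DM15} are of Levi type; the wider notion
also accommodates the intersections which occur in the Mackey formula.

\begin{lemma}\label{cochar}
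If $\bL$ is of Levi type, there is a cocharacter $\lambda$ of $\Go$,
centralized by $\bL$, such that $\Lo=C_\Go(\lambda)$ and
$\bU=\{g\in\Go\mid\lim_{a\to0}\lexp{\lambda(a)}g=1\}$.
\end{lemma}
\begin{proof}
The two equalities hold for the cocharacters of $Z(\Lo)^0$ which pair
positively with all the roots of $\bU$. These form a nonempty set, stable
under addition and under the finite group $\bL/\Lo$. Take the sum of an orbit.
\end{proof}

The following is the definition of \cite[2.2]{DM94}.
\begin{definition}\label{RLG}
Let $\bL$ be $F$-stable of Levi type, and let $(g,l)\in\bG^F\times\bL^F$ act
on $\bY_\bU=\{x\in\bG\mid\cL(x)\in\bU\}$ by $x\mapsto gxl\inv$. For class
functions $f$ on $\bL^F$ and $f'$ on $\bG^F$ we put
\begin{align*}
R_\bL^\bG(f)(g)&=|\bL^F|\inv\sum_{l\in\bL^F}\Lambda((g,l),\bY_\bU)f(l),\\
\sR_\bL^\bG(f')(l)&=|\bG^F|\inv\sum_{g\in\bG^F}\Lambda((g,l),\bY_\bU)f'(g).
\end{align*}
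\end{definition}
These two maps are adjoint. We put $\bY^0_\bU=\bY_\bU\cap\Go$; by Lang's
theorem $\bY_\bU=\bG^F\bY_\bU^0$.

We will need labels for the Lusztig series which do not refer to $F$. For an
$F$-stable torus $\bT$, the Lang map of $\bT$ gives a decomposition
$\cL_*\Qlbar=\bigoplus_{\theta\in\Irr(\bT^F)}\cK_\theta$, where $\bT^F$ acts
on $\cK_\theta$ through $\theta$. Each $\cK_\theta$ is a Kummer local system
(it has rank one and finite order prime to $p$), and
$F^*\cK_\theta\simeq\cK_\theta$. When $F$ is a Frobenius endomorphism the trace
function of $\cK_\theta$ is $\theta\inv$. The map $\theta\mapsto\cK_\theta$ is
an injective homomorphism compatible with restriction to $F$-stable subtori,
and $\cK_\theta$ is unchanged if $(F,\theta)$ is replaced by
$(F^n,\theta\circ N_{F^n/F})$.

A \emph{geometric class} is a $\Go$-conjugacy class $\xi$ of pairs
$(\bT,\cK)$, with $\bT$ a maximal torus of $\Go$ and $\cK$ a Kummer local
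system on $\bT$. We write $(\bT,\theta)\in\xi$ for $(\bT,\cK_\theta)\in\xi$.
By the above, two pairs $(\bT,\theta)$ lie in the same class exactly when they
are geometrically conjugate in the sense of \cite[5.5]{DL}. Let
$\cE(\GoF,\xi)$ be the set of irreducible constituents of the modules
$H^i_c(\bY_\bU^0)\otimes_{\bT^F}\theta$, where $(\bT,\theta)\in\xi$, the group
$\bT\ltimes\bU$ is a Borel subgroup and $i\ge0$. By \cite[6.2, 7.7 and
\S11]{DL}, $\Irr(\GoF)$ is the disjoint union of these sets, the geometric
Lusztig series.

Let $\bL$ be $F$-stable of Levi type, possibly equal to $\bG$, and let
$\chi\in\Irr(\bL^F)$. The constituents of the restriction of $\chi$ to $\LoF$
are $\bL^F$-conjugate. Their series therefore determine a single
$\bG$-conjugacy class of pairs $(\bT,\cK)$, which we denote by $[\chi]$.

\begin{lemma}\label{R series}
If $\rho\in\Irr(\bG^F)$ occurs in $R_\bL^\bG(\chi)$, then $[\rho]=[\chi]$.
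\end{lemma}
\begin{proof}
Let $\chi_0\in\Irr(\LoF)$ lie under $\chi$. Then $\rho$ occurs in some
$H^i_c(\bY_\bU)\otimes_\LoF\chi_0$. This module is induced from $\GoF$, so
some $\rho_0\in\Irr(\GoF)$ lying under $\rho$ occurs in
$H^i_c(\bY^0_\bU)\otimes_\LoF\chi_0$. Now $\chi_0$ occurs in some
$H^j_c(\bY')\otimes_{\bT^F}\theta$, where $\bY'$ is the variety attached to a
Borel subgroup $\bT\ltimes\bU'$ of $\Lo$. Multiplication gives
$\bY^0_\bU\times_\LoF\bY'\simeq\bY^0_{\bU\bU'}$, so by the K\"unneth formula
$\rho_0$ occurs in $H^{i+j}_c(\bY^0_{\bU\bU'})\otimes_{\bT^F}\theta$.
\end{proof}

\section{A global Mackey formula}\label{global}
For connected groups the Mackey formula was proved for large $q$ by Bonnaf\'e
\cite{Bo}, and outside a few cases with $q=2$ by Bonnaf\'e and Michel
\cite{BM}; see also Taylor \cite{Ta}. Cotner \cite{Co} reduced the general
connected case to \cite{Bo} by a base change of large prime degree. He uses
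the independence of the parabolic subgroup, proved for connected groups by
Gaitsgory, Rozenblyum and Varshavsky \cite[8.7.2]{GRV}. For disconnected
groups the formula below was written down by C\'\i a \cite{Ci}. He deduced it
from \cite{BM}, under the hypotheses of that paper, when $p$ does not divide
$|\bG/\Go|$ and the subgroups $(\bL\cap\lexp x\bM)\Go$ are normal in $\bG$.

We borrow two ideas. From \cite[\S6]{DL} and \cite{BM} we take that of
playing the small support of a minimal counterexample against the partition
into Lusztig series. From \cite{Co} we take the base change of large prime
degree, viewed as a restriction of scalars as in \cite{D99}. We apply it to a
single variety which measures the defect of the formula, and so never have to
change the parabolic subgroups.

In this section $\bL$ and $\bM$ are $F$-stable subgroups of Levi type, with
parabolic subgroups $\Po=\Lo\ltimes\bU$ and $\Qo=\Mo\ltimes\bV$. We denote by
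$\cS=\cS_\bG(\bL,\bM)$ the set of $x\in\bG$ for which $\Lo$ and $\lexp x\Mo$
have a maximal torus of $\Go$ in common. For $x\in\cS$ the group
$\bL\cap\lexp x\bM$ is of Levi type in $\bL$ and in $\lexp x\bM$, with
parabolic subgroups $\Lo\cap\lexp x\Qo$ and $\Po\cap\lexp x\Mo$.

\begin{theorem}\label{mackey}
For every reductive group $\bG$, every Steinberg endomorphism $F$ and all
$F$-stable subgroups $\bL$, $\bM$ of Levi type, we have
$$\sR_\bL^\bG\circ R_\bM^\bG=\sum_{x\in[\bL^F\backslash\cS^F/\bM^F]}
R_{\bL\cap\lexp x\bM}^\bL\circ\sR_{\bL\cap\lexp x\bM}^{\lexp x\bM}\circ\ad x.$$
\end{theorem}

We need three lemmas. Let $\Delta$ be the left-hand side minus the right-hand
side, and let $\lambda$, $\mu$ be cocharacters attached to $\bL$, $\bM$ by
Lemma \ref{cochar}. Two cocharacters commute if and only if their images lie
in a common maximal torus, so
\begin{equation}\label{S}
\cS=\{x\in\bG\mid\lambda\text{ and }\lexp x\mu\text{ commute}\}.
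\end{equation}
In particular $\cS$ is closed. We consider the varieties
$$\bZ=\{(u,v,g)\in\bU\times\bV\times\bG\mid uF(g)=gv\},\qquad
\bZ^\flat=\{(u,v,g)\in\bZ\mid g\notin\cS\}.$$
An element $(l,m)\in\bL^F\times\bM^F$ acts on them by
$(u,v,g)\mapsto(\lexp lu,\lexp mv,lgm\inv)$, and we put
$\delta(l,m)=\Lambda((l,m),\bZ^\flat)$. For $h\in\bG^F$, the map
$(u,v,g)\mapsto(u,\lexp hv,gh\inv)$ identifies these objects with those
attached to $\lexp h\bM$, $\lexp h\bV$ and $\lexp hm$.

\begin{lemma}\label{kernel}
For a class function $f$ on $\bM^F$ we have
$$\Delta(f)(l)=|\bM^F|\inv\sum_{m\in\bM^F}\delta(l,m)f(m).$$
In particular $\Delta=0$ if and only if $\delta=0$.
\end{lemma}
\begin{proof}
The map $(y,y')\mapsto(\cL(y),\cL(y'),y\inv y')$ induces a bijective morphism
$(\bY_\bU\times\bY_\bV)/\bG^F\to\bZ$. Hence
$$\Lambda((l,m),\bZ)=|\bG^F|\inv\sum_{g\in\bG^F}
\Lambda((g,l),\bY_\bU)\Lambda((g,m),\bY_\bV),$$
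which is the kernel of $\sR_\bL^\bG\circ R_\bM^\bG$ in the normalization of
the statement.

Let $(u,v,g)\in\bZ$ with $g\in\cS$. Then $F(g)$ lies in $\cS\cap\Po g\Qo$,
which is equal to $\Lo g\Mo$ by \cite[5.6]{DM91}. So this double coset is
$F$-stable. The stabilizer $\Lo\cap\lexp g\Mo$ is connected, so its rational
points form exactly one $(\LoF,\MoF)$-double coset. It follows that
$\bZ\setminus\bZ^\flat$ is the disjoint union, for
$x\in[\bL^F\backslash\cS^F/\bM^F]$, of the stable locally closed subvarieties
$$\bZ_x=\{(u,v,g)\in\bZ\mid g\in\bL^F\Lo x\Mo\bM^F\}.$$
It remains to see that $\Lambda((l,m),\bZ_x)$ is the kernel of the term
indexed by $x$. After replacing $\bM$ by $\lexp x\bM$ we may assume $x=1$. Put
$\bK=\bL\cap\bM$ and
$$\bY'=\{a\in\bL\mid\cL(a)\in\bL\cap\bV\},\qquad
\bY''=\{b\in\bM\mid\cL(b)\in\bM\cap\bU\}.$$
Writing $v'=\cL(a)$ and $u'=\cL(b)$, we define an
$\bL^F\times\bM^F$-equivariant morphism
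$$\varphi:\bY'\times\bY''\times(\bU\cap\bV)\to\bZ_1,\qquad
(a,b,w)\mapsto\bigl(\lexp a{(w\cdot\lexp{v'}{u'})},\lexp b{(wv')},ab\inv\bigr).$$
For any $a\in\bL$, $b\in\bM$ and $g=ab\inv$, the equation $uF(g)=gv$ reads
\begin{equation}\label{PQ}
u^a\cL(a)=v^b\cL(b).
\end{equation}
This shows that $\varphi$ is well defined, and that for given
$(a,b)\in\bY'\times\bY''$ each point of $\bZ$ above $ab\inv$ comes from a
unique $w$.

We claim that $\varphi$ is surjective. By equivariance it is enough to reach
the points with $g=ab\inv$, $a\in\Lo$, $b\in\Mo$. The element \eqref{PQ} lies
in $\Po\cap\Qo=\bK^0(\bL\cap\bV)(\bM\cap\bU)(\bU\cap\bV)$, see
\cite[2.1]{DM91}. Let $k$ be its component in $\bK^0$. Projecting to $\Lo$ and
to $\Mo$ gives $\cL(a)\in k(\bL\cap\bV)$ and $\cL(b)\in k(\bM\cap\bU)$. Choose
$c\in\bK^0$ with $c\inv kF(c)=1$. Then $(ac,bc)\in\bY'\times\bY''$, whence the
claim.

If $(a,b)$ and $(ac,bc)$ both lie in $\bY'\times\bY''$, with $c\in\bK$, then
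$\cL(c)\in\bM\cap\bV=1$. So the fibres of $\varphi$ are the orbits of $\bK^F$
acting by $(a,b,w)\mapsto(ak\inv,bk\inv,\lexp kw)$. As $\bU\cap\bV$ is an
affine space, we get
$$\Lambda((l,m),\bZ_1)=|\bK^F|\inv\sum_{k\in\bK^F}
\Lambda((l,k),\bY')\Lambda((m,k),\bY''),$$
which is the kernel of $R_\bK^\bL\circ\sR_\bK^\bM$.
\end{proof}

\begin{lemma}\label{centralizer}
Let $s$ be the semisimple part of $l\in\bL^F$. If Theorem \ref{mackey} holds
in the group $\bH=C_\bG(s)$, then $\delta(l,m)=0$ for all $m\in\bM^F$.
\end{lemma}
\begin{proof}
The group $\bH$ is $F$-stable, and it is reductive by \cite[1.8]{DM94}. Let
$t$ be the semisimple part of $m$. By \eqref{fixed} we may compute
$\delta(l,m)$ on the fixed points of $(s,t)$ in $\bZ^\flat$, and we may assume
that there is such a point $(u,v,g)$. Then $\lexp gt=s$, $u\in\bU\cap\bH$ and
$\lexp gv\in\lexp g\bV\cap\bH$. These two intersections are connected, since
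the cocharacters $\lambda$ and $\lexp g\mu$ of $\bH$ contract them to $1$.
Hence $F(g)=u\inv\cdot\lexp gv\cdot g\in\bH^0g$, so $\bH^0g$ contains an
element $h\in\bG^F$. Conjugating $\bM$, $\bV$, $\mu$ and $m$ by $h$, we may
assume $t=s$.

Now $\lambda$ and $\mu$ are cocharacters of $\bH$. They show that
$\bL\cap\bH$ and $\bM\cap\bH$ are of Levi type in $\bH$, with unipotent
radicals $\bU\cap\bH$ and $\bV\cap\bH$. By \eqref{S} we have
$\cS_\bH(\bL\cap\bH,\bM\cap\bH)=\cS\cap\bH$. So the fixed points of $(s,t)$
form the variety $\bZ^\flat$ attached to these data in $\bH$, and we conclude
by Lemma \ref{kernel}.
\end{proof}

\begin{lemma}\label{cyclic}
Let $r\ge1$ and $d\ge0$ satisfy $q^r-1>2^d3^{d^2}$. Assume that
$\Go=\bG_1\times\dots\times\bG_r$, where the $\bG_i$ are closed connected
normal subgroups of $\bG$, of rank at most $d$, permuted cyclically by $F$.
Then Theorem \ref{mackey} holds in $\bG$.
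\end{lemma}
\begin{proof}
We argue by induction on $\dim\bG$. If $\lambda$ is central in $\Go$ then
$\bZ^\flat$ is empty by \eqref{S}, so we assume that it is not. Let
$\psi\in\Irr(\bM^F)$ and $f=\Delta(\psi)$; we have to show that $f=0$.

For $s\in\bG^F$ semisimple we have $C_\bG(s)^0=\prod_iC_{\bG_i}(s)^0$, so
$C_\bG(s)$ satisfies the assumptions of the lemma. By induction and Lemma
\ref{centralizer},
\begin{equation}\label{support}
f(l)=0\text{ unless the semisimple part of $l$ centralizes $\Go$.}
\end{equation}

Let $\bS=C_{[\Go,\Go]}(\bL)^0$. This is an $F$-stable torus, central in $\bL$.
It is the product of the tori $\bS_i=C_{[\bG_i,\bG_i]}(\bL)^0$, which $F$
permutes cyclically. A positive multiple of $\lambda$ is, in a unique way, the
sum of a central cocharacter of $\Go$ and of a cocharacter of $[\Go,\Go]$. The
latter is nonzero and centralized by $\bL$, so $\bS\ne1$. The first projection
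identifies $\bS^F$ with $\bS_1^{F^r}$, which has at least $q^r-1$ elements. It
embeds $B=\bS^F\cap Z(\Go)$ in the centre of $[\bG_1,\bG_1]$, which has at
most $2^d$ elements. Thus
\begin{equation}\label{index}
|\bS^F/B|>3^{d^2}.
\end{equation}

We claim that at most $3^{d^2}$ characters of $\bS^F$ occur in the irreducible
constituents $\chi$ of $f$. By Lemma \ref{R series}, applied to each map which
occurs in $\Delta$, all these $\chi$ satisfy $[\chi]=[\psi]$. If $\chi$ lies
over a character of $\LoF$ in the series of $(\bT,\theta)$, then $\bS^F$ acts
on $\chi$ through $\theta|_{\bS^F}$. This character is determined by
$\cK_\theta|_\bS$, and hence by $\cK_\theta|_{\bS_1}$, because
$F^*\cK_\theta\simeq\cK_\theta$. Fix a maximal torus $\bT_0$ of $\Lo$.
Conjugating by an element of $\Lo$, which centralizes $\bS$, we bring
$(\bT,\cK_\theta)$ to the form $(\bT_0,\cK)$. The local systems $\cK$ so
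obtained lie in one orbit of $N_\bG(\bT_0)$. This group acts on the torus
$\bT_0\cap\bG_1\supset\bS_1$ through a finite subgroup of $\GL_e(\BZ)$, with
$e\le d$. By Minkowski's lemma such a subgroup embeds in $\GL_e(\BF_3)$. So
there are at most $3^{d^2}$ possibilities for $\cK|_{\bS_1}$, as claimed.

Suppose that $f(l)\ne0$, and consider the function $\phi:z\mapsto f(lz)$ on
$\bS^F$. If $s$ is the semisimple part of $l$, that of $lz$ is $sz$. So by
\eqref{support} the nonzero function $\phi$ is supported on $B$. It is then
invariant under multiplication by every character of $\bS^F/B$, so its
expansion involves at least $|\bS^F/B|$ characters of $\bS^F$. In view of
\eqref{index} this contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mackey}]
Let $d$ be the rank of $\Go$, and let $r$ be a prime which does not divide
$p|\bG^F|$ and satisfies $q^r-1>2^d3^{d^2}$. We endow $\bG^r$ with the
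Steinberg endomorphism
$$(g_1,\dots,g_r)\mapsto(F(g_r),F(g_1),\dots,F(g_{r-1})),$$
which has the same $q$ as $F$. Let $\tilde\bZ^\flat$ be the variety attached
to its subgroups $\bL^r$, $\bM^r$, with unipotent radicals $\bU^r$, $\bV^r$.
Given $(l,m)\in\bL^F\times\bM^F$, let $\alpha$ be the automorphism of
$\tilde\bZ^\flat$ defined by the diagonal images of $l$ and $m$. Lemma
\ref{cyclic} applies to $\bG^r$, so $\Lambda(\alpha,\tilde\bZ^\flat)=0$.

The cyclic permutation $\tau$ of the factors acts on $\tilde\bZ^\flat$ and
commutes with $\alpha$. Its fixed points form the diagonal copy of
$\bZ^\flat$. The $p'$-part of $\alpha\tau$ generates the same group as
$\alpha_{p'}$ and $\tau$, so \eqref{fixed} gives
$\Lambda(\alpha\tau,\tilde\bZ^\flat)=\delta(l,m)$. On the other hand the
eigenvalues of $\tau$ on cohomology are $r$-th roots of unity. Hence the
integers $\Lambda(\alpha\tau,\tilde\bZ^\flat)$ and
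$\Lambda(\alpha,\tilde\bZ^\flat)$ are congruent modulo a prime ideal above
$r$, and so modulo $r$. Thus $\delta(l,m)$ is divisible by every large enough
prime, and is zero.
\end{proof}

\begin{corollary}\label{independence}
The maps $R_\bL^\bG$ and $\sR_\bL^\bG$ do not depend on the choice of the
parabolic subgroup $\Po$ normalized by $\bL$.
\end{corollary}
\begin{proof}
We use the usual induction on $\dim\bG$, and may assume $\Lo\ne\Go$. Let $R_1$
and $R_2$ be the inductions given by two choices. Theorem \ref{mackey}
expresses $\langle R_if,R_jf\rangle$ by means of Lusztig restrictions in
groups of smaller dimension. So this number does not depend on $(i,j)$, and
$R_1f-R_2f$ has norm zero.
\end{proof}

\section{The Mackey formula on a connected component}\label{component}
From now on $\Gun$ is an $F$-stable connected component of $\bG$. As in
\cite{DM15}, a class function on $\GunF$ is a function invariant under
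conjugation by $\GoF$, and a ``Levi'' of $\Gun$ is a nonempty set
$\Lun=N_\Gun(\Lo\subset\Po)$. For $\Lun$ $F$-stable, $R_\Lun^\Gun$ and
$\sR_\Lun^\Gun$ are given by the formulas of Definition \ref{RLG} with
$\GunF$, $\LunF$, $\bY^0_\bU$ in place of $\bG^F$, $\bL^F$, $\bY_\bU$. They are
the restrictions of the maps attached to the groups generated by $\Gun$ and
$\Lun$; see \cite[2.4]{DM15} and the comments which follow it.

\begin{corollary}\label{mackey coset}
Let $\Lun$ and $\Mun$ be any two $F$-stable ``Levis'' of $\Gun$, and let
$\cS^1=\{x\in\cS_\Go(\Lo,\Mo)\mid\Lun\cap\lexp x\Mun\ne\emptyset\}$.
\begin{enumerate}
\item[(i)] We have
$$\sR_\Lun^\Gun\circ R_\Mun^\Gun=\sum_{x\in[\LoF\backslash(\cS^1)^F/\MoF]}
R_{\Lun\cap\lexp x\Mun}^\Lun\circ
\sR_{\Lun\cap\lexp x\Mun}^{\lexp x\Mun}\circ\ad x.$$
\item[(ii)] Assume that $\sigma\in\Lun\cap\Mun$ induces a quasi-central
automorphism of $\Go$ which commutes with $F$. Put $\bH=C_\Go(\sigma)^0$,
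$\bL'=C_\Lo(\sigma)^0$ and $\bM'=C_\Mo(\sigma)^0$. Then the sum may be taken
over $[\bL'^F\backslash\cS_\bH(\bL',\bM')^F/\bM'^F]$.
\end{enumerate}
\end{corollary}
The form (ii) is the formula of \cite[Theorem 2.6]{DM15}.
\begin{proof}
We may assume that $\Gun$ generates $\bG$. We apply Theorem \ref{mackey} to
the groups $\bL$, $\bM$ generated by $\Lun$, $\Mun$, and to a function
supported on $(\Mun)^F$. Since $\bL^F$ meets every component of $\bG$, we may
take the representatives $x$ in $\Go$. Since $\bG/\Go$ is abelian, all the
maps in the formula preserve the property of being supported in $\Gun$. So
only the $x\in\cS^1$ contribute. For such an $x$ the coset
$\Lun\cap\lexp x\Mun$ generates $\bL\cap\lexp x\bM$ and has a rational point,
whence $\bL^Fx\bM^F\cap\Go=\LoF x\MoF$. This proves (i).

In (ii), $\lambda$ and $\mu$ are cocharacters of $\bH$ with centralizers
$\bL'$ and $\bM'$. By \eqref{S} we thus have
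$\cS_\bH(\bL',\bM')\subset\cS^1$. It is enough to show that the induced map
$$\bL'\backslash\cS_\bH(\bL',\bM')/\bM'\to\Lo\backslash\cS^1/\Mo$$
is bijective, since on both sides the stabilizers are connected and the
rational double cosets correspond to the $F$-stable ones. The target is the
set of $\sigma$-stable double cosets in $\cS_\Go(\Lo,\Mo)$.

This assertion does not involve $F$, and we may conjugate $\lambda$ and $\mu$
separately under $\bH$. Let $\bT\subset\bB$ be a $\sigma$-stable pair formed
of a maximal torus and a Borel subgroup of $\Go$, with Weyl group $W$. By
\cite[1.8 and 1.15]{DM94}, $(\bT^\sigma)^0$ is a maximal torus of $\bH$ with
Weyl group $W^\sigma$. We may assume that $\lambda$ and $\mu$ take values in
it. We may also assume that they are dominant, because the shortest element of
$W$ making a $\sigma$-fixed cocharacter dominant is $\sigma$-fixed. Their
stabilizers are then standard parabolic subgroups $W_I$ and $W_J$, and our map
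becomes
$$W_I^\sigma\backslash W^\sigma/W_J^\sigma\to(W_I\backslash W/W_J)^\sigma.$$
It is surjective since the shortest element $w$ of a $\sigma$-stable double
coset is $\sigma$-fixed. Each element of that double coset is uniquely of the
form $awb$, with $b\in W_J$ and $a\in W_I$ shortest in
$a(W_I\cap\lexp w{W_J})$. If the element is $\sigma$-fixed then so are $a$ and
$b$, which gives the injectivity.
\end{proof}

\section{Shintani descent}\label{shintani}
The commutation of Shintani descent with Lusztig induction was proved by
Eftekhari \cite{E} for ``tori'' and large $q$. For general ``Levis'' it was
proved by Digne \cite{D99} and by Digne and Michel \cite[8.1]{DM15}, when the
element $\sigma$ below is quasi-central and semisimple and $p$ is good for
$C_\Go(\sigma)^0$. For connected groups it can also be approached through
character sheaves when their induction is known to agree with Lusztig
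induction, as it is for large $q$ or connected centre (see \cite{Lu,Sh} and
\cite[3.4]{Ge}).

The proof in \cite{DM15} depends on the twisting operator fixing the unipotent
classes, which fails in bad characteristic. We use instead a Galois
automorphism. The expression of numbers of points on Deligne--Lusztig
varieties as traces of intertwining operators is due to Asai, Lusztig, and
Digne and Michel (see \cite{DM85}). The link between twisting and power maps
is also classical; compare \cite{Ka}.

Let $\sigma$ be \emph{any} element of $\Gun$, and write $\sigma F$ for
$\ad\sigma\circ F$. This endomorphism has a power in common with $F$, so it is
a Steinberg endomorphism. By Lang's theorem the classes of $\GunF$ are the
$\Go$-orbits of commuting pairs in $\Gun\times\Go F$, inside the abstract group
$\bG\rtimes\langle F\rangle$. Likewise the classes of $(\Gun)^{\sigma F}$ are
the orbits of commuting pairs in $\Gun\times\Gun F$. The map
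$(g,\phi)\mapsto(g,g\phi)$ thus gives a bijection between the two sets of
classes, which preserves the centralizers. Explicitly, it sends
$g=x\sigma F(x)\inv$, with $x\in\Go$, to $g'=g^x$. As in \cite[\S8]{DM15}, we
denote by $\ShFsF$ the isometry on class functions given by
$\ShFsF(f)(g')=f(g)$.

Let $g=x\sigma F(x)\inv$ and $l=y\sigma F(y)\inv$ be two elements of $\GunF$,
and put $g'=g^x$, $l'=l^y$. We define automorphisms of finite order of the
variety $\Go$ by $\Sigma(b)=gbl\inv$ and $\Sigma'(b)=g'bl^{\prime-1}$. They
commute with $F$ and $\sigma F$ respectively, and direct substitution shows
that
\begin{equation}\label{transport}
b\mapsto xby\inv\ \text{ transforms the pair }(\Sigma',\sigma F)
\text{ into }(\Sigma,\Sigma F).
\end{equation}

For $m\ge1$ such that $F^m$ is a Frobenius endomorphism we put
\begin{equation}\label{Xm}
X_m=(\Go)^{\Sigma F^m},\qquad\Phi=\ad l\circ F^m,\qquad\Gamma=(\Go)^\Phi.
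\end{equation}
Then $\Phi$ is a Frobenius endomorphism of $\Go$ which commutes with $F$. The
finite set $X_m$ is nonempty by Lang's theorem, and $\Gamma$ acts simply
transitively on it by right multiplication. The map $F$ permutes $X_m$, and
$F^m=\Sigma\inv$ on $X_m$.

\begin{theorem}\label{sh R}
Let $\Lun$ be an $F$-stable ``Levi'' of $\Gun$ and let $\sigma\in\Lun$. Then,
with no assumption on $\sigma$, $p$ or $q$,
$$\ShFsF\circ R_\Lun^\Gun=R_\Lun^\Gun\circ\ShFsF\quad\text{and}\quad
\ShFsF\circ\sR_\Lun^\Gun=\sR_\Lun^\Gun\circ\ShFsF.$$
\end{theorem}
\begin{proof}
We use the above notation with $l\in\LunF$ and $y\in\Lo$. Since descent
preserves centralizers, both equalities mean that the Lefschetz number of
$(g,l)$ on $\bY_\bU^0$ equals that of $(g',l')$ on the analogous variety for
$\sigma F$. For a map $\Psi:\Go\to\Go$ put
$\bY(\Psi)=\{b\in\Go\mid\Psi(b)\in b\bU\}$. As $y$ normalizes $\bU$, by
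\eqref{transport} we have to prove that
$\Lambda(\Sigma,\bY(F))=\Lambda(\Sigma,\bY(\Sigma F))$.

The varieties $\bY(\Sigma F)$ and $\bY(\Sigma_pF)$ have the same fixed points
under $\Sigma_{p'}$. By \eqref{fixed} we may therefore replace the first by the
second. By \eqref{count} it is then enough to prove that
\begin{equation}\label{points}
|\bY(F)\cap X_m|=|\bY(\Sigma_pF)\cap X_m|
\end{equation}
for all multiples $m$ of a suitable integer.

Let $W$ be the Weyl group of $\Go$. Choose $n$ such that $F^n$ is a Frobenius
endomorphism stabilizing $\bU$, and $a\ge2$ such that $u^{p^a}=1$ for every
unipotent $u\in\Go$. Put $N=(n|W|)!$ and let $m$ be a multiple of $p^aN$. Then
$\Phi$ stabilizes $\Lo$ and $\bU$. Let $\hat U\in\BQ\Gamma$ be the sum of the
elements of $\bU^\Phi$, and let $A$ be the endomorphism
$v\mapsto F(v)\hat U$ of the vector space $\BQ X_m$ with basis $X_m$. For
$b\in X_m$, the coefficient of $b$ in $A(b)$ is $1$ if $F(b)\in b\bU$ and $0$
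otherwise. So the left-hand side of \eqref{points} is $\Trace(A)$. In the same
way the right-hand side is $\Trace(A\Sigma_p)$.

The operator $A$ commutes with $F^n$. We have $A^n=\Pi F^n$, where $\Pi$ is
right multiplication by $\pi=F^{n-1}(\hat U)\cdots F(\hat U)\hat U$. Let $\BK$
be the field generated by the $p^a$-th roots of unity and by all the roots of
unity of order prime to $p$.

\begin{lemma}\label{degree}
The eigenvalues of $\Pi$ have degree at most $|W|$ over $\BK$.
\end{lemma}
\begin{proof}
By Brauer's theorem $\BK$ is a splitting field for $\Gamma$ and for
$L=(\Lo)^\Phi$. A nonzero eigenvalue of $\Pi$ is an eigenvalue of $\pi$ on
$E\hat U$, for some simple right $\BK\Gamma$-module $E$. Since $\pi$ commutes
with $L$, it is an eigenvalue of a $\BK$-linear endomorphism of
$\Hom_L(\rho,E\hat U)$, for some simple $\BK L$-module $\rho$. The dimension of
this space is the multiplicity of $E$ in the Harish-Chandra induction of
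$\rho$. This is at most the multiplicity of $E$ in the module $I$ induced from
the cuspidal support of $\rho$. Finally $\langle I,I\rangle\le|W|$, by the
Mackey formula for Harish-Chandra induction.
\end{proof}

The Galois group over $\BK$ of the field of all roots of unity is
$1+p^a\BZ_p$, through its action on the roots of $p$-power order. Its $N$-th
powers form the subgroup $1+p^aN\BZ_p$, which contains $1-m$. So there is an
$N$-th power $\gamma$ in $\Gal(\overline\BQ/\BK)$ which raises the roots of
unity of $p$-power order to the power $1-m$. Being an $N$-th power, $\gamma$
fixes every number of degree at most $n|W|$ over $\BK$.

We triangularize simultaneously the commuting operators $A$, $F^n$, $\Pi$ and
$\Sigma=F^{-m}$. Let $\alpha$, $\beta$, $\varpi$ and $\zeta$ be their entries
at one diagonal position. Then $\beta$ is a root of unity,
$\alpha^n=\varpi\beta$ and $\zeta=\beta^{-m/n}$. The entry of $\Sigma_p$ is
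the $p$-part $\zeta_p$. Choose $\omega$ with $\omega^n=\beta$, so that
$\omega^{-m}=\zeta$. We have $(\alpha/\omega)^n=\varpi$, so $\gamma$ fixes
$\alpha/\omega$ by Lemma \ref{degree}. Moreover
$\gamma(\omega)=\omega\,\omega_p^{-m}=\omega\zeta_p$. Hence
$\gamma(\alpha)=\alpha\zeta_p$. Summing over the diagonal we get
$$\Trace(A\Sigma_p)=\gamma(\Trace(A))=\Trace(A),$$
because $\Trace(A)$ is an integer. This is \eqref{points}.
\end{proof}

\section{Shintani descent and Lusztig series}\label{series}
For $\bG$ connected and $\sigma=1$, the map $\ShFsF$ is the twisting operator
on the class functions of $\bG^F$. Digne and Michel conjectured in
\cite[Conjecture 5]{DM20} that it preserves the span of each geometric Lusztig
series. As they observe, this holds when the almost characters are known to be
proportional to characteristic functions of character sheaves, for instance by
the work of Shoji \cite{Sh} on groups with connected centre. We prove the
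conjecture in general, together with its analogue for an arbitrary component.

We need one more known result. Let $\Phi$ be a Frobenius endomorphism of
$\Go$, let $\bT$ be a $\Phi$-stable maximal torus contained in a Borel subgroup
$\bB$, and let $\theta\in\Irr(\bT^\Phi)$. Consider the variety
$\{(h,a\bB)\in\Go\times\Go/\bB\mid h^a\in\bB\}$. Let $p_1$ be its first
projection, let $p_2$ send $(h,a\bB)$ to the image of $h^a$ in $\bT$, and put
$E_\theta=Rp_{1!}p_2^*\cK_\theta$. Then, for all $p$ and $q$,
\begin{equation}\label{comparison}
\text{some isomorphism $\Phi^*E_\theta\simeq E_\theta$ has trace function
$R_\bT^\Go(\theta\inv)$.}
\end{equation}
This is due to Lusztig \cite[1.14]{Lu} and Shoji \cite[II, 5.5]{Sh}; see also
\cite[8.6]{GRV}.

For each $\chi\in\Irr(\GoF)$ invariant under $\GunF$, choose an extension to
$\langle\GunF\rangle$ and let $\tilde\chi$ be its restriction to $\GunF$. The
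$\tilde\chi$ form an orthonormal basis of the class functions on $\GunF$. For
a geometric class $\xi$, let $\cC_\xi(\GunF)$ be the span of the $\tilde\chi$
with $\chi\in\cE(\GoF,\xi)$.

\begin{theorem}\label{sh series}
For every $\sigma\in\Gun$ and every geometric class $\xi$, the map $\ShFsF$
sends $\cC_\xi(\GunF)$ onto $\cC_\xi((\Gun)^{\sigma F})$.
\end{theorem}
\begin{proof}
The orthogonal projector on $\cC_\xi(\GunF)$ has kernel function
$\kappa_\xi(g,l)=\sum_\chi\tilde\chi(g)\overline{\tilde\chi(l)}$, where $\chi$
runs over the invariant characters in $\cE(\GoF,\xi)$. Let $\kappa'_\xi$ be the
same function for $\sigma F$. We have to show that
$\kappa'_\xi(g',l')=\kappa_\xi(g,l)$ for all $g,l\in\GunF$. We use the notation
\eqref{Xm}, and denote by $e_\xi=\sum_{h\in\Gamma}e_\xi(h)h$ the central
idempotent of $\BC\Gamma$ attached to $\cE(\Gamma,\xi)$.

\begin{lemma}\label{kappa}
The number $\kappa_\xi(g,l)$ is the trace of $v\mapsto F\inv(v)e_\xi$ on
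$\BC X_m$.
\end{lemma}
\begin{proof}
This trace is $P_\xi(g,l)=\sum_{b\in X_m}e_\xi(\cL(b))$. Both
$\sum_\xi P_\xi(g,l)$ and $\sum_\xi\kappa_\xi(g,l)$ are equal to the number of
$b\in\GoF$ fixed by $\Sigma$, the second by the orthogonality relations. Let
$M_\xi$ be the space of functions on $\GoF$ spanned by the matrix coefficients
of the representations in $\cE(\GoF,\xi)$. The sum of the $M_\xi$ is direct,
and $g_0\mapsto\kappa_\xi(g_0g,l)$ lies in $M_\xi$. So it is enough to show
that $g_0\mapsto P_\xi(g_0g,l)$ lies in $M_\xi$. Note that $\Phi$, $\Gamma$ and
$e_\xi$ do not depend on $g$.

The regular character of $\Gamma$ is a linear combination of Deligne--Lusztig
characters \cite[7.5]{DL}. Hence $h\mapsto e_\xi(h)$ is a linear combination
of the characters $R_\bT^\Go(\theta\inv)$ of $\Gamma$ with
$(\bT,\theta)\in\xi$, and we may replace it by one of them. We have
$\cL\circ\Sigma F^m=\Phi\circ\cL$. By \eqref{comparison} and Grothendieck's
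trace formula,
$$\sum_{b\in X_m}R_\bT^\Go(\theta\inv)(\cL(b))=
\sum_i(-1)^i\Trace\bigl((\Sigma F^m)^*\mid H^i_c(\Go,\cL^*E_\theta)\bigr).$$
The group $\GoF$ acts on these spaces through left translations. Replacing $g$
by $g_0g$ composes the operator with the action of $g_0\inv$. It therefore
suffices to show that the constituents of $H^*_c(\Go,\cL^*E_\theta)$ lie in
$\cE(\GoF,\xi\inv)$, where $\xi\inv$ is the class of
$(\bT,\cK_\theta\inv)$; their duals then lie in $\cE(\GoF,\xi)$.

By base change this cohomology is that of the variety
$\{(b,a\bB)\mid\cL(b)^a\in\bB\}$, with coefficients in the inverse image of
$\cK_\theta$. The projection to $\Go/\bB$ is $\GoF$-invariant, so by the Leray
spectral sequence it is enough to treat the fibre above one point $a\bB$. Let
$\bU$ be the unipotent radical of $\bB$. By the Bruhat decomposition we may
choose the representative $a$ such that $\cL(a)\in\bU n$, where
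$\lexp n{F(\bT)}=\bT$. Write $n=\cL(c)$ with $c\in\Go$, and let $\bB'$, $\bT'$,
$\bU'$, $\cK'$ be the conjugates of $\bB$, $\bT$, $\bU$, $\cK_\theta$ by $c$.
The torus $\bT'$ is $F$-stable. The map $b\mapsto bac\inv$ identifies the fibre
with $\{z\in\Go\mid\cL(z)\in\bB'\}$, and the coefficients with the inverse
image of $\cK'$ under the map sending $z$ to the image of $\cL(z)$ in $\bT'$.

Multiplication identifies the last variety with
$\bY^0_{\bU'}\times_{\bT'^F}\bT'$, where the map to $\bT'$ becomes
$(z,t)\mapsto\cL(t)$. By the K\"unneth and projection formulas, the cohomology
of the fibre is
$$\bigoplus_{\eta\in\Irr(\bT'^F)}
\bigl(H^*_c(\bY^0_{\bU'})\otimes_{\bT'^F}\eta\bigr)\otimes
H^*_c(\bT',\cK_\eta\otimes\cK').$$
A nontrivial Kummer local system on a torus has no compactly supported
cohomology. So only a character $\eta$ with
$\cK_\eta\simeq\cK^{\prime-1}$ can contribute, and then
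$(\bT',\eta)\in\xi\inv$, as required.
\end{proof}

Now take for $m$ a multiple of $|\bG^F|$ such that $F^m$ and $(\sigma F)^m$ are
Frobenius endomorphisms, and apply the lemma also to $\sigma F$, $g'$ and $l'$.
As $\Sigma^m=1$, the map \eqref{transport} sends the fixed points of
$\Sigma'(\sigma F)^m$ onto $X_m$. It matches the two right actions through
$\ad y$, which preserves geometric classes because $y\in\Go$. Hence
$\kappa'_\xi(g',l')$ is the trace of $v\mapsto(\Sigma F)\inv(v)e_\xi$ on
$\BC X_m$.

On $X_m$ we have $\Sigma F=F^{1-m}$ and $F^{m^2}=1$, so $F$ and $\Sigma F$
generate the same group. The bijective endomorphism $F$ of $\Go$ commutes with
$\Phi$, so it permutes the Lusztig series of $\Gamma$, and hence the subspaces
$\BC X_me_\xi$. If the subspace indexed by $\xi$ is not stable, both traces
vanish. Otherwise they are the traces of $F\inv$ and of $(F\inv)^{1-m}$ on this
subspace. Thus $\kappa'_\xi(g',l')=\gamma(\kappa_\xi(g,l))$, where $\gamma$ is
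the Galois automorphism raising the $m^2$-th roots of unity to the power $1-m$.
By its definition $\kappa_\xi(g,l)$ lies in the field of $m$-th roots of unity,
on which $\gamma$ is trivial. The theorem follows.
\end{proof}

\end{document}
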